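\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Gap}{\mathrm{Gap}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}

\begin{document}

\title[Short linear dependencies]{Short linear dependencies and the
Exponential Time Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Assuming the Exponential Time Hypothesis, we show that time
$N^{\Omega(K)}$ is needed to tell a linear code of length $N$ and
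minimum distance at most $K$ from one whose minimum distance exceeds
any prescribed function of $K$. The same holds for nearest codewords,
and for shortest and closest lattice vectors.
\end{abstract}

\maketitle

\section{Introduction}

Computing the minimum distance of a linear code is one of the oldest
algorithmic questions in coding theory. Berlekamp, McEliece and van
Tilborg \cite{BMT} conjectured that it is NP-hard, and Vardy
\cite{Vardy} proved this. On the other hand, exhaustive search
decides in time $N^{K+O(1)}$ whether a code of length $N$ has minimum
distance at most $K$. Downey and Fellows \cite{DF} asked whether $K$
can be removed from the exponent, both for binary codes (the Even Set
problem) and for short vectors in integer lattices.

In \cite{BBE}, Bhattacharyya et al.\ showed that these problems are
W[1]-hard under randomized reductions. For binary codes their result
covers approximation within any constant factor. In \cite{BCGR},
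Bennett, Cheraghchi, Guruswami and Ribeiro extended this to all
finite fields, and to lattices in the $\ell_p$ norms with $p>1$; for
deterministic reductions see \cite{HLLO}.

The optimal exponent is a finer question. In \cite{Man}, Manurangsi
ruled out time $N^{o(K)}$ for approximating the nearest codeword and
the closest lattice vector within any constant. He assumed randomized
Gap-ETH, a strengthening of the Exponential Time Hypothesis (ETH).
Under the same assumption, this time bound is obtained in \cite{BCGR}
for the minimum distance over $\F_q$ within factors below
$2q/(2q-1)$, and for the shortest vector within factors below
$2^{1/p}$. Larger factors are reached there by tensoring, which
replaces $K$ by a power of $K$, and the authors ask for reductions
that achieve larger factors with only linear growth of $K$. In
\cite{LLL}, Li, Lin and Liu asked whether the optimal exponent for
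all constant factors follows from ETH alone; they obtained exponents
$K^{\delta}$, with $\delta>0$ depending on the factor. Recently Gupta,
Lin and Zheng \cite{GLZ} obtained the optimal exponent under ETH for
the nearest codeword problem and \textit{some} constant factor.

In this paper we answer both questions, with no restriction on the
factor. Given integers $T\geq K$, denote by $\Gap(K,T)$ the following
promise problem. The input is a matrix $A$ with entries in
$\{0,\pm1\}$, the larger of whose two dimensions is denoted by $N$.
One has to distinguish between the cases
\begin{itemize}
\item[(Y)] $Az=0$ over $\Z$ for some non-zero $0/1$ vector $z$ of
weight at most $K$;
\item[(N)] over every field, every non-zero solution of $Az=0$ has
weight greater than $T$.
\end{itemize}
We prove the following (see Theorem \ref{thmSound} and
$\S$\ref{sTime}):

\begin{thm}\label{thmMain}
\textup{(1)} Assume ETH. There are constants $c>0$ and $K_0$ such
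that, for all integers $T\geq K\geq K_0$, no algorithm solves
$\Gap(K,T)$ in time $O(N^{cK})$.

\textup{(2)} Assume randomized ETH. There are constants $c>0$ and
$K_0$ such that, for all $K\geq K_0$, no randomized algorithm solves
$\Gap(K,T)$ with $T=\max(K,\lfloor N^{c/K^2}\rfloor)$ in time
$O(N^{cK})$.
\end{thm}

The constant $c$ does not depend on $T$. Hence under ETH, for
arbitrary functions $f$ and $g$, no algorithm running in time
$f(K)N^{o(K)}$ distinguishes minimum distance at most $K$ from minimum
distance greater than $g(K)$. In $\S$\ref{sLast}, we deduce this over
every finite field, together with the corresponding statements for
nearest codewords and for lattices in all $\ell_p$ norms with
$1\leq p<\infty$.

In $\S$\ref{sCubic}, we spread a satisfying assignment over $O(K)$
overlapping pieces, using curves with many rational points. As in
\cite{ABSS}, the equations $Az=0$ will say that signed measures on
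the possible values of the pieces have matching marginals. Such
systems usually have short solutions unrelated to any assignment, for
example measures on a single piece all of whose marginals vanish. In
$\S$\ref{sColl}, we show that the supports of such measures move in
families of very small dimension. In $\S$\ref{sSep}, we avoid these
families by passing to the fibres of a generic polynomial map. There
are few enough fibres for the reduction to try all of them.

\vspace{0.1in}

\noindent\textbf{Notation.} The symbols below keep their meaning in
all sections.

$\bullet$ $[n]=\{1,\dots,n\}$. The \textit{weight} of a vector is the
number of its non-zero coordinates. Logarithms are to base $2$.

$\bullet$ $\eps=10^{-3}$, and $t$ is a power of $2$ so large that
\begin{equation}\label{eqt}
t^{-2}\leq \eps/2,\qquad t^7\exp\left(-\frac{\eps t}{28\log
t}\right)<\frac12 .
\end{equation}

$\bullet$ $\ell=16t^4$, $q=\ell^2$, and $\Omega$ is an algebraic
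closure of $\F_q$.

$\bullet$ $k\geq t^7$ is a power of $\ell$. $I$ and $J$ are disjoint
index sets of sizes $E=12t^4k$ and $D=2tk$. We identify $J$ with
$[D]$.

$\bullet$ For a vector space $M$, $M[Z]_k$ (resp.\ $M[Y,Z]_k$) is the
space of polynomials with coefficients in $M$ and degree less than
$k$ in each variable.

$\bullet$ For an $\F_q$-space $V$ and a field $F\supset\F_q$, we put
$V(F)=V\otimes_{\F_q}F$.

\section{Cubic systems}\label{sCubic}

We begin with the two results from the literature on which the proof
depends. ETH is the assertion of \cite{IP} that, for some $\delta>0$,
3SAT on $n$ variables cannot be decided in time $O(2^{\delta n})$.
Randomized ETH asserts the same for algorithms with bounded two-sided
error.

\begin{thm}\label{thmIPZ}
If ETH (resp.\ randomized ETH) holds, then there is $s>0$ such that no
deterministic (resp.\ randomized) algorithm decides 3SAT for formulas
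with $m$ clauses in time $O(2^{sm})$.
\end{thm}
\begin{proof}
This follows from the sparsification lemma; see \cite{IPZ}.
\end{proof}

\begin{thm}\label{thmGS}
For every $i\geq1$ there is a smooth, projective, geometrically
irreducible curve over $\F_{\ell^2}$ of genus at most $\ell^i$ with at
least $(\ell-1)\ell^i$ rational points.
\end{thm}
\begin{proof}
Take the $i$th curve in the tower of Garcia and Stichtenoth
\cite{GS}.
\end{proof}

Let $\varphi$ be a formula with $m$ clauses, each having three
literals, not necessarily distinct. Put $r=3\lceil m/k^2\rceil$ and
let $w\geq 2r$. For a $k\times k$ array $y$ with entries in $\F_q^w$,
denote by $y^{(i)}\in(\F_q^w)^{2k}$ its $i$th row followed by its
$i$th column. The next lemma uses the routing of a Clos network
\cite{Clos}.

\begin{lem}\label{lemCubic}
One can construct, in time polynomial in $m,k,w$, polynomial maps
$Q_1,\dots,Q_k:(\F_q^w)^{2k}\to(\F_q^w)^{2k}$ of degree at most $3$
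such that $\varphi$ is satisfiable if and only if some array $y$
satisfies $Q_i(y^{(i)})=0$ for all $i$.
\end{lem}
\begin{proof}
After repeating clauses, we can divide them into $k$ groups of $kr/3$
clauses. Let $g(o)\in[k]$ be the group containing the occurrence $o$
of a literal. Let $\tau$ be a permutation of the occurrences whose
cycles are the sets of occurrences of the individual variables.

The bipartite multigraph with one edge $(g(o),g(\tau o))$ for each
$o$ is $kr$-regular, so it is a union of $kr$ perfect matchings.
Collecting these $r$ at a time, we obtain a colouring $\chi$ of the
occurrences by $[k]$ for which both maps
$$
o\mapsto(g(o),\chi(o)),\qquad o\mapsto(\chi(o),g(\tau o))
$$
are $r$-to-one onto $[k]^2$. Assign to $o$ a coordinate $v_o$ of the
entry of $y$ in position $(g(o),\chi(o))$, and a coordinate $v'_o$ of
the entry in position $(\chi(o),g(\tau o))$. Since $w\geq2r$, all of
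these coordinates can be taken distinct.

Impose the equations $v_o^2=v_o$ and, for each clause, the cubic
equation in the $v_o$ which says that the clause holds. Each of these
involves a single $y^{(g(o))}$. Impose also $v_o=v'_o$, which involves
only $y^{(\chi(o))}$, and $v'_o=v_{\tau o}$, which involves only
$y^{(g(\tau o))}$. This system is solvable exactly when $\varphi$ is
satisfiable. Each index $i$ receives at most $4kr\leq 2kw$ equations.
These, padded with zeros, are the components of $Q_i$.
\end{proof}

We now interpolate the $Q_i$ along a curve. Algebraic geometry codes
are used for a similar purpose in \cite{BKKMS}, and vector-valued
encodings of 3SAT appear in \cite{GLRSW}.

\begin{prop}\label{propCode}
There are $\F_q$-spaces $U$, $W$ with $k^2\leq\dim U\leq25k^2$ and
$\dim W=4k$, and linear maps $\rho_a:U\to W$, $a\in I$, all depending
only on $t$ and $k$, with the following properties.
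\begin{enumerate}
\item For every $\F_q$-space $M$, a non-zero element of $U\otimes M$
is killed by at most $12k$ of the $\rho_a$.
\item Given $\varphi$ and $w\geq2r$, there are subsets $\cP_a\subset
W\otimes\F_q^w$, with membership decidable in time polynomial in $m$
and $w$, such that the following hold. If $\varphi$ is satisfiable,
then some $f\in U\otimes\F_q^w$ has $\rho_af\in\cP_a$ for all $a$. If
some $f$ has $\rho_af\in\cP_a$ for more than $12k$ indices $a$, then
$\varphi$ is satisfiable.
\end{enumerate}
\end{prop}
\begin{proof}
Since $(\ell-1)k\geq E+k+1$, Theorem \ref{thmGS} gives a curve over
$\F_q$ of genus at most $k$ with distinct rational points $P_\infty$,
$P_1,\dots,P_k$ and $R_a$, $a\in I$. By the Riemann--Roch theorem
there are $e_1,\dots,e_k\in L(3kP_\infty)$ with
$e_i(P_{i'})=\delta_{ii'}$. Let $\cL=L(12kP_\infty-\sum_i P_i)$, so
$\dim\cL\leq12k$. Put
$$
U=\F_q^{k\times k}\oplus\cL^{2k},\qquad W=\F_q^{2k}\oplus\F_q^{2k}.
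$$
For an array $y$ let $\hat y=\sum_i e_iy^{(i)}$, and define
$\rho_a(y,h)=(\hat y(R_a),h(R_a))$.

If $(y,h)\neq0$, then some coordinate of $(\hat y,h)$ is a non-zero
element of $L(12kP_\infty)$, and has at most $12k$ zeros. This proves
(1) for $M=\F_q$. The general case follows by choosing a basis of
$M$.

Let $\cP_a$ consist of the pairs $(u,u')$ with $\sum_i
e_i(R_a)Q_i(u)=u'$. The coordinates of $\sum_ie_iQ_i(\hat y)$ lie in
$L(12kP_\infty)$, and its value at $P_i$ is $Q_i(y^{(i)})$. So if $y$
solves the system of Lemma \ref{lemCubic}, we can take
$f=(y,\sum_ie_iQ_i(\hat y))$. Conversely, suppose
$\rho_a(y,h)\in\cP_a$ for more than $12k$ indices. Then
$\sum_ie_iQ_i(\hat y)-h$ has more than $12k$ zeros, so it vanishes.
Evaluating at $P_i$ gives $Q_i(y^{(i)})=0$.
\end{proof}

\section{Collisions}\label{sColl}

Let $V$ be a set with a finite family of maps $(\pi_c)_{c\in C}$
defined on it.

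\begin{defn}
An element $u$ of a finite set $X\subset V$ \textit{collides at $c$}
in $X$ if $\pi_cu=\pi_cv$ for some $v\in X-\{u\}$. We call $X$
\textit{tangled} if it is non-empty and each of its elements collides
at $\eps|C|$ or more indices.
\end{defn}

\begin{defn}
Suppose $V$ is a finite dimensional $\Omega$-space and the $\pi_c$ are
linear. For a finite set $X\subset V$ put
$$
\La(X)=\{(z_u)\in V^X\ |\ \pi_cz_u=\pi_cz_v\text{ whenever }
\pi_cu=\pi_cv\}.
$$
The family $(\pi_c)$ is \textit{$\theta$-rigid} if
$\dim\La(X)\leq\theta\,|X|\dim V$ for every tangled $X$.
\end{defn}

\begin{prop}\label{propLow}
Suppose every non-zero vector of $V$ is killed by at most $t^{-4}|C|$
of the $\pi_c$. Then $(\pi_c)$ is $(1+4/\eps)t^{-2}$-rigid.
\end{prop}
\begin{proof}
Put $p=t^{-2}$ and let $X$ be tangled. Form $X_1\subset X$ by keeping
each element independently with probability $p$. Fix $u\in X$. For
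every $c$ at which $u$ collides, choose one $v\neq u$ in $X$ with
$\pi_cv=\pi_cu$, and let $n_v$ be the number of times $v$ is chosen.
Then $n_v\leq p^2|C|$ and $n:=\sum n_v\geq\eps|C|$.

The sum $\sum_{v\in X_1}n_v$ has mean $pn\geq2p^2|C|$ and variance at
most $p^3|C|n$. Call $u$ exceptional if this sum is at most $p^2|C|$.
By Chebyshev's inequality, this has probability at most $4p/\eps$.
Hence $X_1$ can be chosen so that its union $X_0$ with the exceptional
elements has size at most $(1+4/\eps)p|X|$.

If $(z_u)\in\La(X)$ vanishes on $X_0$, then each remaining $z_u$ is
killed by more than $p^2|C|$ of the maps, so it is zero. Thus $\La(X)$
embeds into $V^{X_0}$.
\end{proof}

For polynomials evaluated at generic points we need a much stronger
bound. Put $S=t^7$. Fix distinct $\xi_1,\dots,\xi_k\in\Omega$ and let
$F_0=\F_q(\xi_1,\dots,\xi_k)$. Choose $x_1,\dots,x_D\in\Omega$
successively so that $F_j:=F_{j-1}(x_j)$ satisfies
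$$
[F_j:F_{j-1}]\geq 2kDS.
$$
In particular, the $x_j$ are distinct.

\begin{prop}\label{propGen}
For every finite dimensional $\Omega$-space $M$, the family of maps
$u\mapsto u(x_j)$, $j\in J$, on $M[Z]_k$ is $3t^{-7}$-rigid.
\end{prop}

The proof takes three lemmas. The treatment of small sets, through
connected graphs with disjoint sets of colours, follows the method of
Matou\v{s}ek, P\v{r}\'{\i}v\v{e}tiv\'{y} and \v{S}kovro\v{n}
\cite{MPS} and of Hair and Sahai \cite{HS}. Here we also need to
control tangled sets of arbitrary size.

Let $X\subset M[Z]_k$ be finite. For $G\subset J$, join $u,v\in X$ if
$u(x_j)=v(x_j)$ for some $j\in G$, and let $\kappa(G)$ be the number
of components of this graph. An index $j$ \textit{crosses} $B\subset
X$ if $u(x_j)=v(x_j)$ for some $u\in B$ and $v\in X-B$. Note that
$\La(X)=M\otimes\La_0(X)$, where $\La_0(X)$ consists of the families
$(p_u)_{u\in X}$ in $\Omega[Z]_k$ satisfying
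\begin{equation}\label{eqLa}
p_u(x_j)=p_v(x_j)\quad\text{whenever}\quad u(x_j)=v(x_j).
\end{equation}

\begin{lem}\label{lemSpec}
If $G_1,\dots,G_k\subset J$ are pairwise disjoint, then
$$
\dim\La_0(X)\leq\sum_{i=1}^k\kappa(G_i)+\frac{|X|}{2S}.
$$
\end{lem}
\begin{proof}
Write (\ref{eqLa}) as a linear system in the coefficients of the
$p_u$, with at most $|X|$ equations for each $j$. Put $y_j=\xi_i$ if
$j\in G_i$, and $y_j=\xi_1$ if $j$ lies in no $G_i$. In the matrix of
the system, replace $x_j$ by $y_j$ for $j=D,D-1,\dots,1$, in this
order.

Consider the step $j$. With an indeterminate in place of $x_j$, the
entries of the matrix are polynomials over $F_{j-1}$. Let $n$ be its
rank and let $\Delta$ be a non-zero $n\times n$ minor. Then
$\deg\Delta\leq k|X|$. If the rank at $x_j$ is $n-e$, then $\Delta$
vanishes to order at least $e$ at $x_j$, and hence at each of its
conjugates over $F_{j-1}$. Therefore $e\leq|X|/(2DS)$. The rank at
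$y_j$ is at most $n$, so this step lowers the dimension of the
solution space by at most $|X|/(2DS)$.

For a solution of the final system, $u\mapsto p_u(\xi_i)$ is constant
on the components defined by $G_i$. Since $p_u$ is determined by its
values at $\xi_1,\dots,\xi_k$, these solutions form a space of
dimension at most $\sum\kappa(G_i)$.
\end{proof}

Call a subset of $X$ \textit{small} if it is non-empty, proper, and
has at most $S$ elements.

\begin{lem}\label{lemMerge}
Let $0<\eta\leq1$, and suppose every small subset of $X$ is crossed by
at least $\eta D$ indices. For a uniformly random $G\subset J$ of size
$t$, the expected number of small components is at most
$|X|\exp(-\eta t/2)$.
\end{lem}
\begin{proof}
Reveal the elements of $G$ one at a time. A current component is
crossed by none of the indices already revealed. If it is small, the
next index therefore crosses it with probability at least $\eta$.
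Every newly formed small component is a union of at least two crossed
small components. So the number of small components drops by at least
half the number of those which are crossed. At each step its
expectation is thus multiplied by at most $1-\eta/2$.
\end{proof}

\begin{lem}\label{lemSmall}
If $1\leq|X|\leq S$, then some element of $X$ collides at no more than
$\eps D/2$ indices.
\end{lem}
\begin{proof}
Put $\eta=\eps/(2\log S)$. We claim that every $X'\subset X$ with
$|X'|\geq2$ has a non-empty proper subset which is crossed in $X'$ by
fewer than $\eta D$ indices. Suppose not. By Lemma \ref{lemMerge} and
(\ref{eqt}), a random set of $t$ indices connects $X'$ with
probability greater than $1/2$. Splitting $J$ at random into $2k$ sets
of size $t$, we find $k$ disjoint sets each of which connects $X'$.
Lemma \ref{lemSpec} gives $\dim\La_0(X')\leq k$. Hence $\La_0(X')$,
and with it $\La(X')$, consists of constant families. But $\La(X')$
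contains the non-constant family $z_u=u$. This proves the claim.

By passing repeatedly to the smaller side of such a cut, we obtain a
chain $X=X_0\supset\dots\supset X_n=\{u\}$ with $n\leq\log S$, in
which $X_{i+1}$ is crossed in $X_i$ by fewer than $\eta D$ indices.
Every index at which $u$ collides in $X$ crosses one of these cuts.
There are at most $\eta D\log S=\eps D/2$ such indices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propGen}]
Let $X$ be tangled. By Lemma \ref{lemSmall}, $|X|>S$. By the same
lemma, a small $B\subset X$ has an element which collides in $B$ at no
more than $\eps D/2$ indices. That element collides in $X$ at $\eps D$
or more indices, so at least $\eps D/2$ indices cross $B$.

At most $|X|/S$ components fail to be small. Hence by Lemma
\ref{lemMerge} and (\ref{eqt}), the mean of $\kappa(G)$ over the sets
of size $t$ is at most
$$
|X|/S+|X|\exp(-\eps t/4)\leq 2|X|/S.
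$$
So $J$ has a partition into $2k$ sets on which the mean of $\kappa$ is
at most $2|X|/S$. Apply Lemma \ref{lemSpec} to the $k$ sets with the
smallest $\kappa$. This gives $\dim\La_0(X)\leq3k|X|/S$, and the
proposition follows on multiplying by $\dim M$.
\end{proof}

\section{Separated sets}\label{sSep}

\begin{defn}
A subset of $V$ is \textit{$T$-separated}, with respect to
$(\pi_c)_{c\in C}$, if it contains no tangled set of size at most $T$.
\end{defn}

\begin{lem}\label{lemAvg}
Let $X$ be a subset of a $T$-separated set, with $|X|\leq T$. The
number of elements which collide at $c$ in $X$ has mean at most
$2\eps|X|$ over $c\in C$.
\end{lem}
\begin{proof}
No subset of $X$ is tangled, so we can list $X$ as $u_1,\dots,u_n$ in
such a way that $u_i$ collides in $\{u_i,\dots,u_n\}$ at fewer than
$\eps|C|$ indices. In a fibre of $\pi_c|_X$ with at least two
elements, all but the last collide with a later one. So the number of
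elements colliding at $c$ is at most twice the number of those which
collide at $c$ with a later element.
\end{proof}

The next construction is in the spirit of the variety evasive sets of
\cite{DKL}.

\begin{prop}\label{propHash}
Let $V$ be a finite dimensional $\F_q$-space, and let $(\pi_c)_{c\in
C}$ be a $\theta$-rigid family on $V(\Omega)$ defined over $F_D$. Put
$h=\lfloor4\theta\dim V\rfloor+1$.
\begin{enumerate}
\item For every $T$ there is a polynomial map
$H:V(\Omega)\to\Omega^h$ all of whose fibres are $T$-separated.
\item Let $F\supset F_D$ be a finite subfield of $\Omega$ with
$10T^{|C|}\leq|F|^{h/4}$. With probability at least $89/90$, all
fibres of a uniformly random function $H:V(F)\to F^h$ are
$T$-separated.
\end{enumerate}
\end{prop}
\begin{proof}
A tangled set has at least two elements. Fix $2\leq n\leq T$. For an
ordered tangled set $X$ of size $n$, the subspace $\La(X)\subset
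V(\Omega)^n$ contains $X$ and depends only on $|C|$ equivalence
relations on $[n]$. Hence all such $X$ lie in a union of at most
$n^{n|C|}$ subspaces $\La$. Each of these is defined over $F_D$ and
has dimension less than $hn/4$.

(1) Let $\cH$ be the space of polynomial maps $V(\Omega)\to\Omega^h$
of degree less than $T$. Such maps take arbitrary values at $n$
distinct points. So being constant on a given $n$-tuple of distinct
points is a linear condition on $\cH$ of codimension $h(n-1)\geq
hn/2$. Consider the variety of pairs $(X,H)\in\La\times\cH$ such that
$X$ has distinct entries and $H$ is constant on $X$. Its dimension is
at most $\dim\La+\dim\cH-hn/2<\dim\cH$. There are finitely many $n$
and $\La$, so the images of these varieties do not cover $\cH$.

(2) The expected number of ordered tangled subsets of $V(F)$ of size
at most $T$ on which $H$ is constant is at most
$$
\sum_{n=2}^T T^{n|C|}\,|F|^{hn/4}\,|F|^{-hn/2}\leq\sum_{n\geq2}10^{-n}
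=\frac1{90}. \qedhere
$$
\end{proof}

We will use four families, built from the spaces of Proposition
\ref{propCode}:
$$
\begin{array}{lll}
V_1=W[Y,Z]_k, & \alpha\mapsto\alpha(x_j,Z), & j\in J;\\[2pt]
V_2=W[Z]_k, & \gamma\mapsto\gamma(x_j), & j\in J;\\[2pt]
V_3=U[Z]_k, & \beta\mapsto\beta(x_j), & j\in J;\\[2pt]
V_4=U[Z]_k, & \beta\mapsto\rho_a\beta, & a\in I.
\end{array}
$$
The first three are $3t^{-7}$-rigid by Proposition \ref{propGen}.
Since $12k=t^{-4}E$, the fourth is $(1+4/\eps)t^{-2}$-rigid by
Propositions \ref{propCode} and \ref{propLow}. Let $h_1,\dots,h_4$ be
the integers attached to them in Proposition \ref{propHash}. Each
$h_i$ is at least $t^{-7}k^2$, and
\begin{equation}\label{eqh}
h_1,h_3=O(t^{-7}k^3),\qquad h_2=O(t^{-7}k^2),\qquad h_4=O(t^{-2}k^3),
\end{equation}
with absolute implied constants.

\section{Linear dependencies}\label{sDep}

Let $\varphi$ be a formula as in $\S$\ref{sCubic}. Let $F\supset F_D$
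be a finite subfield of $\Omega$ such that
\begin{equation}\label{eqw}
w:=[F:\F_q]\cdot k(k+1)/2\geq 2r.
\end{equation}
Identify $\F_q^w$, as an $\F_q$-space, with the space of symmetric
polynomials in $F[Y,Z]_k$. Then $U\otimes\F_q^w$ becomes the space of
symmetric polynomials in $U(F)[Y,Z]_k$, and $\cP_a$ becomes a set of
symmetric polynomials in $V_1(F)$. Throughout this section we assume
given functions $H_i:V_i(F)\to F^{h_i}$, $1\leq i\leq4$, whose fibres
are $T$-separated.

A \textit{key} $\la$ is a collection of vectors
$$
\la_a\in F^{h_1},\qquad\la_{aj}\in F^{h_2},\qquad\la_j\in
F^{h_3+h_4}\qquad(a\in I,\ j\in J).
$$
It determines the sets of \textit{labels}
\begin{align*}
\cA_a&=\{\alpha\in\cP_a\ |\ H_1(\alpha)=\la_a,\
H_2(\alpha(x_j,Z))=\la_{aj}\text{ for all }j\in J\},\\
\cA_j&=\{\beta\in U(F)[Z]_k\ |\ (H_3(\beta),H_4(\beta))=\la_j\}.
\end{align*}
Form a graph on $I\cup J$ by joining each $a\in I$ to each $j\in J$,
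and any two distinct $j,l\in J$ to each other. For adjacent $v,v'$
define a map $\pi_{vv'}$ on $\cA_v$ by
$$
\pi_{aj}\alpha=\alpha(x_j,Z),\qquad\pi_{ja}\beta=\rho_a\beta,\qquad
\pi_{jl}\beta=\beta(x_l).
$$
The maps $\pi_{vv'}$ and $\pi_{v'v}$ have the same target. We say that
$u\in\cA_v$ and $u'\in\cA_{v'}$ are \textit{compatible} if
$\pi_{vv'}u=\pi_{v'v}u'$.

Take an unknown $z_{v,u}$ for each vertex $v$ and each $u\in\cA_v$.
For every edge $vv'$ and every $\gamma$ in the corresponding target,
impose the equation
\begin{equation}\label{eqMarg}
\sum_{\pi_{vv'}u=\gamma}z_{v,u}=\sum_{\pi_{v'v}u'=\gamma}z_{v',u'}.
\end{equation}
Let $A_\la$ be the matrix of this system. Its entries lie in
$\{0,\pm1\}$. Since $|F|\geq(E+D)^2$, both of its dimensions are at
most
\begin{equation}\label{eqN}
N_0:=|F|^{26k^3}.
\end{equation}

\begin{thm}\label{thmSound}
If $\varphi$ is satisfiable, then for some key $\la$ the system
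$A_\la z=0$ has a $0/1$ solution of weight $E+D$. Conversely, if for
some key it has a non-zero solution of weight at most $T$ over some
field, then $\varphi$ is satisfiable.
\end{thm}
\begin{proof}
Suppose $\varphi$ is satisfiable, and take $f$ as in Proposition
\ref{propCode}. Assign $\rho_af$ to the vertex $a$ and $f(x_j,Z)$ to
the vertex $j$. Define $\la$ by the values of the $H_i$, so that these
polynomials are labels. Since $f$ is symmetric, they are compatible
along every edge. Their indicator vector is the required solution.

Now let $z\neq0$ be a solution of weight at most $T$. Put
$$
X_v=\{u\in\cA_v\ |\ z_{v,u}\neq0\},\qquad\mu=\max_v|X_v|.
$$
Call $u\in X_v$ \textit{isolated at $v'$} if no other element of $X_v$
has the same image under $\pi_{vv'}$. Let $n(v,v')$ be the number of
elements of $X_v$ which are not isolated at $v'$, and put $n(j,j)=0$.
Let $n(a,j,l)$ be the number of elements of $\pi_{aj}(X_a)\subset
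V_2(F)$ which collide at $l$ in that set. By the definition of the
labels and Lemma \ref{lemAvg},
\begin{equation}\label{eqAvg}
n(a,j),\quad n(j,a),\quad n(j,l),\quad n(a,j,l)
\end{equation}
each have mean at most $2\eps\mu$ over their last argument, when the
other arguments are fixed.

If $u\in X_v$ is isolated at $v'$, then the left side of
(\ref{eqMarg}) for $\gamma=\pi_{vv'}u$ is non-zero. So $u$ is
compatible with some element of $X_{v'}$. In particular,
$|X_{v'}|\geq|X_v|-n(v,v')$. Taking $v$ with $|X_v|=\mu$ and averaging
over $v'\in J$, we get
\begin{equation}\label{eqSize}
\frac1D\sum_{j\in J}|X_j|\geq(1-2\eps)\mu.
\end{equation}
Define a partial injection $\sigma_{vv'}$ from $X_v$ to $X_{v'}$ by
setting $\sigma_{vv'}u=u'$ when $u$ and $u'$ are compatible, $u$ is
isolated at $v'$, and $u'$ is isolated at $v$. It is undefined on at
most $n(v,v')+n(v',v)$ elements. Let $\sigma_{jj}$ be the identity.

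Say that $(l,a)\in J\times I$ is \textit{good for} $\beta\in X_j$ if
$\sigma_{jl}\beta$ and $\sigma_{ja}\beta$ are defined and compatible,
and \textit{bad} otherwise. Fix $j,l,a$. The three labels
$$
\alpha=\sigma_{ja}\beta,\qquad\beta'=\sigma_{jl}\beta,\qquad
\alpha'=\sigma_{la}\beta'
$$
are defined for all $\beta\in X_j$, with at most
$$
n(j,a)+n(a,j)+n(j,l)+n(l,j)+n(l,a)+n(a,l)
$$
exceptions. When they are defined,
$$
\alpha(x_j,x_l)=\rho_a\beta(x_l)=\rho_a\beta'(x_j)=\alpha'(x_l,x_j)
=\alpha'(x_j,x_l).
$$
If $\alpha=\alpha'$, then $(l,a)$ is good for $\beta$. If not, then
$\pi_{aj}\alpha\neq\pi_{aj}\alpha'$, because $\alpha$ is isolated at
$j$. In that case $\pi_{aj}\alpha$ collides at $l$ in $\pi_{aj}(X_a)$.
The map $\beta\mapsto\pi_{aj}\alpha$ is injective, so this happens for
at most $n(a,j,l)$ elements $\beta$.

By (\ref{eqAvg}), the number of $\beta\in X_j$ for which $(l,a)$ is
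bad has mean at most $14\eps\mu$ over $(j,l,a)$. Comparing with
(\ref{eqSize}), we find $j\in J$ and $\beta\in X_j$ for which the
proportion of bad pairs is at most $14\eps/(1-2\eps)<1/32$. Fix this
$\beta$, and write $\beta_l=\sigma_{jl}\beta$ and
$\alpha_a=\sigma_{ja}\beta$ whenever these are defined.

It remains to glue these labels, which is a simple case of the
agreement arguments used in low-degree testing; cf.\ \cite{RS}. Let
$J'$ be the set of $l$ lying in at most $E/4$ bad pairs, and $I'$ the
set of $a$ lying in at most $D/2$ bad pairs. Then $|J-J'|\leq D/8$ and
$|I-I'|\leq E/16$. Given $l,l'\in J'$, there are at least $E/2>12k$
indices $a$ for which both $(l,a)$ and $(l',a)$ are good. For each of
them
$$
\rho_a\beta_l(x_{l'})=\alpha_a(x_l,x_{l'})=\alpha_a(x_{l'},x_l)
=\rho_a\beta_{l'}(x_l).
$$
By part (1) of Proposition \ref{propCode},
\begin{equation}\label{eqSym}
\beta_l(x_{l'})=\beta_{l'}(x_l)\qquad\text{for all }l,l'\in J'.
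\end{equation}

Choose $J''\subset J'$ of size $k$, and let $f\in U(F)[Y,Z]_k$ be the
polynomial with $f(x_l,Z)=\beta_l$ for $l\in J''$. By (\ref{eqSym}),
$f(Y,Z)-f(Z,Y)$ vanishes on a $k\times k$ grid, so $f$ is symmetric.
For $l'\in J'$ and $l\in J''$ we then have
$\beta_{l'}(x_l)=\beta_l(x_{l'})=f(x_{l'},x_l)$. Hence
$\beta_{l'}=f(x_{l'},Z)$ for every $l'\in J'$.

Finally, let $a\in I'$. The pair $(l,a)$ is good for at least
$3D/8\geq k$ indices $l\in J'$, and for these
$\alpha_a(x_l,Z)=\rho_af(x_l,Z)$. Therefore
$\rho_af=\alpha_a\in\cP_a$. Since $|I'|>12k$, part (2) of Proposition
\ref{propCode} shows that $\varphi$ is satisfiable.
\end{proof}

\section{Running time}\label{sTime}

\begin{proof}[Proof of Theorem \ref{thmMain}]
(1) Let $s$ be the constant of Theorem \ref{thmIPZ}. We first estimate
the cost of the construction for fixed $t$, $k$ and $T$. Choose
polynomial maps $H_1,\dots,H_4$ by part (1) of Proposition
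\ref{propHash}. Their coefficients lie in a finite field $F'\supset
F_D$. These maps, the points $x_j$, and the curve of $\S$\ref{sCubic}
do not depend on the formula, so they can be built into the algorithm.

Given a formula with $m$ clauses, let $F$ be the smallest extension of
$F'$ satisfying (\ref{eqw}). Then $[F:\F_q]\leq4r/k^2+[F':\F_q]$. Once
$m$ is large in terms of $t$, $k$ and $T$, this gives
$$
\log|F|=O(mk^{-4}\log t).
$$
Here and in the next three displays the implied constants are
absolute. By (\ref{eqh}), the number of keys is
\begin{equation}\label{eqKeys}
|F|^{Eh_1+EDh_2+D(h_3+h_4)}=|F|^{O(k^4/t)}=2^{O(m(\log t)/t)}.
\end{equation}
The field $F$ and any one matrix $A_\la$ can be constructed by
enumeration. By (\ref{eqN}), for large $m$ this takes time
\begin{equation}\label{eqBuild}
N_0^{O(1)}=2^{O(m(\log t)/k)}.
\end{equation}

We now choose the constants. Fix $t$, depending only on $s$, so that
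(\ref{eqKeys}) is at most $2^{sm/4}$. Given $K$, let $k$ be the
largest power of $\ell$ with $14t^4k\leq K$. Then $E+D\leq K<224t^8k$.
Choose $K_0$ so that, for $K\geq K_0$, we have $k\geq t^7$ and
(\ref{eqBuild}) is at most $2^{sm/4}$. Since
$$
N_0^{cK}=2^{O(c\,m\,t^8\log t)},
$$
we can choose $c>0$ so that $N_0^{cK}\leq2^{sm/4}$. Both $c$ and $K_0$
depend only on $s$.

Suppose an algorithm solves $\Gap(K,T)$ in time $O(N^{cK})$ for some
$T\geq K\geq K_0$. Run it, with this time limit, on $A_\la$ for every
key $\la$, and accept the formula if some run answers (Y). By Theorem
\ref{thmSound}, a satisfiable formula gives at least one matrix of
type (Y), and an unsatisfiable formula gives only matrices of type
(N). So we have decided 3SAT in time $O(2^{sm/2})$, contrary to
Theorem \ref{thmIPZ}.

(2) Use the constant $s$ for randomized algorithms, and make the same
choices, with $F'=F_D$. Decrease $c$ so that $26c\leq1/(50t^{11})$.
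Put $T=\lfloor N_0^{c/K^2}\rfloor$, which is at least $K$ for large
$m$. Since $K\geq k$,
$$
T^E\leq|F|^{26ckE}\leq|F|^{0.24\,t^{-7}k^2}.
$$
Each $h_i$ is at least $t^{-7}k^2$, and $D\leq E$. So for large $m$,
part (2) of Proposition \ref{propHash} applies to all four families.
Choose the $H_i$ at random, once, as tables with at most $N_0$
entries. With probability at least $86/90$, all their fibres are
$T$-separated.

Now proceed as in (1), repeating each run of the assumed algorithm
$O(m)$ times and taking the majority answer. Since $N\leq N_0$ for
every $A_\la$, an unsatisfiable formula again gives only matrices of
type (N). This decides 3SAT with bounded error in time $O(m2^{sm/2})$,
contrary to Theorem \ref{thmIPZ}.
\end{proof}

\section{Codes and lattices}\label{sLast}

Fix a field which is either finite or $\Q$, and a real number
$p\geq1$. We consider four minimization problems:
\begin{enumerate}
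\item[(a)] the least weight of a non-zero word in a linear code over
the fixed field;
\item[(b)] the least Hamming distance from a given vector to such a
code;
\item[(c)] the least value of $\|z\|_p^p$ on the non-zero vectors of
an integer lattice;
\item[(d)] the least value of $\|z-z_0\|_p^p$ on an integer lattice,
for a given integer vector $z_0$.
\end{enumerate}
Codes and lattices are given by bases, and $n$ denotes the length of
the input. In each case, exhaustive search decides in time $n^{O(K)}$
whether the optimum is at most $K$. Problem (a) over $\F_2$ is Even
Set.

\begin{cor}
Assume ETH. For each of the problems \textup{(a)--(d)} there are
constants $c'>0$ and $K_1$ such that, for all $T\geq K\geq K_1$, no
algorithm running in time $O(n^{c'K})$ distinguishes optimum at most
$K$ from optimum greater than $T$. In particular, for arbitrary
functions $f$ and $g$ with $g(K)\geq K$, no algorithm running in time
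$f(K)n^{o(K)}$ distinguishes optimum at most $K$ from optimum greater
than $g(K)$.
\end{cor}
\begin{proof}
Let $A$ be an instance of $\Gap(K,T)$. Compute in polynomial time a
basis of its kernel, over the fixed field for (a) and (b), and over
$\Z$ for (c) and (d). If the kernel is zero, answer (N).

For a $0/1$ vector, $\|z\|_p^p$ equals the weight, and for every
integer vector it is at least the weight. So in (a) and (c) the kernel
has optimum at most $K$ in case (Y), and greater than $T$ in case (N).

For (b) and (d), consider for each column $i$ the set of kernel
vectors with $z_i=1$. If this set is non-empty, it is a coset of the
code or lattice $\{z\ |\ Az=0,\ z_i=0\}$, and a representative can be
found in polynomial time. Use that representative as the target. In
case (Y) one of the resulting instances has optimum at most $K$. In
case (N) all of them have optimum greater than $T$.

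Thus $\Gap(K,T)$ reduces to at most $N$ instances of length
$N^{O(1)}$. The first claim follows from Theorem \ref{thmMain} by
taking $c'$ small and $K_1$ large. For the second, fix a sufficiently
large $K$ and take $T=\lceil g(K)\rceil$.
\end{proof}

\end{document}
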